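\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem*{theoremstar}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{theorem}

\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\scrC}{\mathscr{C}}
\newcommand{\scrD}{\mathscr{D}}
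\newcommand{\scrF}{\mathscr{F}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Coherent cohomology of the Emerton--Gee stack}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the structure sheaf of the Emerton--Gee stack has no higher cohomology, in the following sense: in each positive degree, the cohomology groups of its closed algebraic substacks form a pro-zero system. There is no restriction on the rank, the $p$-adic field, or the prime. It follows that the mod $p$ \'etale cohomology of the stack vanishes in degrees at least two, and that all line bundles on its special fiber lift to characteristic zero.
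\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\QQ_p$. The moduli stack $\calX$ of \'etale $(\varphi,\Gamma)$-modules of rank $d$, constructed by Emerton and Gee \cite{EG}, glues the deformation spaces of all $d$-dimensional mod $p$ representations of $G_K$ into one formal algebraic stack. It is the space of parameters of the categorical $p$-adic Langlands program \cite{EGH}, in which representations of $\GL_d(K)$ are expected to give rise to complexes of coherent sheaves on $\calX$. For $\GL_2(\QQ_p)$ and $p\geq5$, such a functor has been constructed by Dotto, Emerton and Gee \cite{DEG}.

A basic question about coherent sheaves on a moduli stack is whether its structure sheaf has higher cohomology. For the stack of $\ell$-adic parameters of $\GL_d$ with $\ell\neq p$ it does not \cite[Theorem~VIII.3.6]{FS}; the same is true of the stack of principal bundles on a complex curve for a simply connected semisimple group \cite{teleman1}. The $\ell$-adic stack is a union of quotients of affine schemes by a reductive group, and the question there is one of invariant theory. The geometry of $\calX$ is quite different. Already for $\GL_2(\QQ_p)$, the closed points with given determinant form a chain of projective lines \cite{DEG}, so one has to control all the infinitesimal neighborhoods of a projective curve.

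In this paper we answer the question for $\calX$. As $\calX$ is a formal stack, its derived ring of functions is an inverse system of complexes, indexed by the closed algebraic substacks. We show that this system is concentrated in degree zero.

\begin{theoremstar}
Let $p$ be any prime, let $K$ be any finite extension of $\QQ_p$, and let $d\geq1$. Let $\calX$ be the Emerton--Gee stack of rank $d$ for $K$, either over $\ZZ_p$ or reduced modulo $p$. For every closed algebraic substack $\calZ\subseteq\calX$ and every $i>0$, there is a closed algebraic substack $\calZ'\supseteq\calZ$ such that the restriction map
\[
H^i(\calZ',\calO_{\calZ'})\longrightarrow H^i(\calZ,\calO_{\calZ})
\]
is zero.
\end{theoremstar}

In particular $H^i(\calX,\calO_\calX)=0$ for $i\geq2$, and every class in $H^1(\calX,\calO_\calX)$ dies on every closed algebraic substack. The group $H^1(\calX,\calO_\calX)$ itself is identified with $\varprojlim^1H^0(\calZ,\calO_\calZ)$; we do not study degree zero here, and we do not prove that this $\varprojlim^1$ vanishes. Among the other consequences of the theorem are that Frobenius is nilpotent on $H^i(\calX_\red,\calO)$ for $i>0$, that $H^i_{\text{\'et}}(\calX_\red,\ZZ/p)=0$ for $i\geq2$, and that line bundles lift from the special fiber.

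The earlier results known to us concern degree zero. Hjelle, Jaburi, Knak, Lee and Wang \cite{HJKLW} computed the functions on generic irreducible components of $\calX_\red$ for $K$ unramified. For the rigid analytic stack of $(\varphi,\Gamma)$-modules over the Robba ring, the description of global functions conjectured in \cite{EGH} follows from work of Le, Strauch and Wang together with that of Mikami; see \cite[\S5.5]{mikami}. We know of no previous vanishing theorem for the higher cohomology of $\calO_\calX$ in any rank $d\geq2$.

The proof passes through the stack $\calW$ of $(\varphi,\Gamma)$-modules equipped with a $\Gamma$-stable lattice. This is a union of finite type pieces, each of which is the fixed locus of a correspondence. Its cohomology is therefore a Hochschild homology group, as in \cite{BZN}. We bound that group by degenerating $\varphi$ to a constant map and $\Gamma$ to the trivial action. Semicontinuity applies to this degeneration only after one truncates by the length of weights, a device which we take from van der Kallen's work on representations of Borel subgroups \cite{vdK}. To descend from $\calW$ to $\calX$, we show that the direct image of $\calO_\calW$ is topologically free. Here we use a version of the argument of Ellingsrud and Str\o mme \cite{ES}, which extracts generators from the class of the diagonal.

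\subsubsection*{Structure of the paper}

In \S\ref{S:lattices}, we recall what we need about $\calX$ and introduce the stack of stable lattices.

In \S\ref{S:fibers}, we study functions on the fibers of $\calW\to\calX$, and show that they all come from invariants of the lattice alone.

In \S\ref{S:vanishing}, we deduce the main theorem from a vanishing theorem for the finite type pieces of $\calW$ (Theorem~\ref{T:key}). The latter is proved in \S\ref{S:proof}.

In \S\ref{S:applications}, we give the applications.

\subsubsection*{Notation}

Put $\FF=\overline{\FF}_p$. Complexes are indexed cohomologically, and a complex is \emph{connective} if it has no cohomology in positive degrees. An inverse system is \emph{pro-zero} if each term receives the zero map from some later term. A \emph{pro-isomorphism} is a map with pro-zero kernel and cokernel.

A \emph{test algebra} is an animated $\FF$-algebra $R$ such that $\pi_0R$ is of finite type and $\bigoplus_i\pi_iR$ is a finite $\pi_0R$-module. Stacks over $\FF$ are viewed as functors on test algebras. All fiber products and zero loci are derived; thus the structure sheaf of a zero locus is a Koszul complex.

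An \emph{ind-stack} is a sequential colimit of derived algebraic stacks of finite type with bounded coherent structure sheaves. A map from a stack of the latter kind to an ind-stack factors through some term, uniquely up to passing to a later term. Hence the cohomology groups of the terms form pro-vector spaces which do not depend on the presentation.

\section{Lattices in families of $(\varphi,\Gamma)$-modules}\label{S:lattices}

In this section we reduce to characteristic $p$, check that the moduli description of $\calX$ remains valid for derived rings, and construct the stack $\calW$.

\subsection{The Emerton--Gee stack}

As in \cite{EG}, the group $\Gamma\cong\ZZ_p$ is the Galois group of the cyclotomic $\ZZ_p$-extension of $K$. We use the following results.

\begin{theorem}\label{T:known}\leavevmode
\begin{itemize}
\item[(1)] The stack $\calX$ is a noetherian formal algebraic stack, and $\calX_\red$ is of finite type over $\FF_p$. Its $\FF$-points are the representations $\bar\rho:G_K\to\GL_d(\FF)$, and their framed deformation rings are versal rings.
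\item[(2)] The Herr complex of an \'etale $(\varphi,\Gamma)$-module over a finite type $\FF$-algebra is perfect with amplitude $[0,2]$. It commutes with finite type base change, and computes Galois cohomology at $\FF$-points.
\item[(3)] Over any base, the projective lattices of bounded height in an \'etale $\varphi$-module form a proper algebraic space of finite presentation.
\item[(4)] The framed deformation rings are complete intersections, flat over $\ZZ_p$ of relative dimension $d^2+d^2[K:\QQ_p]$.
\end{itemize}
\end{theorem}
\begin{proof}
For (1), see \cite[Theorem~1.2.1 and \S3.6]{EG}. For (2), see \cite[\S5.1]{EG}. For (3), see \cite[\S3.1]{EG}, which builds on \cite{PR}. Part (4) is \cite[Theorem~1.1]{BIP}.
\end{proof}

Let $\calX_j$ be the closed substack defined by the $j$th power of the ideal of $\calX_\red$. These are cofinal among closed algebraic substacks, so the main theorem says that $(H^i(\calX_j,\calO))_j$ is pro-zero for $i>0$.

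\begin{lemma}\label{L:mod p}
It suffices to prove the main theorem for the base change of $\calX$ to $\FF$.
\end{lemma}
\begin{proof}
The statement over $\FF$ implies the one over $\FF_p$ by flat base change. Since $\calX$ is flat over $\ZZ_p$, the sheaf $\calO_\calX/p^a$ is a successive extension of copies of $\calO_\calX/p$. By the Artin--Rees lemma, these extensions give exact sequences of pro-objects after restriction to the $\calX_j$. This proves the statement modulo $p^a$. Finally, every closed algebraic substack is killed by a power of $p$.
\end{proof}

\begin{hypothesis}
Until \S\ref{S:applications}, the symbol $\calX$ denotes the base change to $\FF$.
\end{hypothesis}

\begin{notation}\label{N:discs}
For an $\FF$-algebra $R$, the coefficient ring of the theory is $(k_\infty\otimes_{\FF_p}R)((u))$, where $k_\infty((u))$ is the field of norms. It is a product of copies of $R((u))$. A topological generator $\gamma_0$ of $\Gamma$ permutes the factors in cycles of a common length $h$. Choose a set $J$ of representatives of the cycles and put $\gamma=\gamma_0^h$. A module with a semilinear action of $\gamma_0$ is the same thing as a module over the factors indexed by $J$ with a semilinear action of $\gamma$. On each factor we compose $\varphi$ with a suitable power of $\gamma_0$, and are left with the rings
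\[
\bfE^+_R=R[[u]]^J,\qquad \bfE_R=R((u))^J
\]
and two commuting $R$-linear endomorphisms, defined over $\FF$, with the following properties.
\begin{itemize}
\item[(i)] The automorphism $\gamma$ preserves each factor and has infinite order on it, and $\gamma(u)\equiv u\pmod{u^2}$.
\item[(ii)] The endomorphism $\varphi$ permutes the factors, and $\varphi(u)$ is $u^p$ times a unit.
\end{itemize}
A \emph{$\gamma$-module} is a projective module $M$ of rank $d$ with an isomorphism $\gamma^*M\cong M$. A \emph{$\gamma$-lattice} is a $\gamma$-module over $\bfE_R^+$. A point of $\calX(R)$ is a $\gamma$-module $D$ over $\bfE_R$ with an equivariant isomorphism $D\cong\varphi^*D$, such that the action of $\gamma$ extends continuously to $\ZZ_p$.

If $D=M[1/u]$ for a $\gamma$-lattice $M$, continuity means that each $M/u^bM$ is fixed by some $\gamma^{p^n}$. By (i), this holds if and only if $\gamma$ is unipotent on $M/uM$.
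\end{notation}

For a test algebra $R$, let $\calX^\der(R)$ be the space of $\gamma$-modules $D$ over $\bfE_R$ with an equivariant isomorphism $D\cong\varphi^*D$, whose base change to $\pi_0R$ lies in $\calX$. The next statement is due to Min \cite{min} in the language of Laurent $F$-crystals; we include a proof in the present language.

\begin{prop}\label{P:classical}
We have $\varinjlim_j\calX_j\cong\calX^\der$ as functors on test algebras.
\end{prop}
\begin{proof}
The two sides agree on discrete algebras. A test algebra $R$ is obtained from $\pi_0R$ by finitely many square-zero extensions by shifts of finite modules. The liftings of $D$ along such an extension are governed by the Herr complex $C$ of $\End(D)$, tensored with the module. By Theorem~\ref{T:known}(2) and induction, $\calX^\der$ is a stack with tangent complex $C[1]$. In particular there is a map from left to right, and it suffices to compare cotangent complexes.

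A chart of $\calX$ has the form $\Spf S$, with $S$ a quotient of some $\FF[x_1,\dots,x_r][[y_1,\dots,y_{r'}]]$. If $\mathfrak a$ is an ideal of definition, then $\varinjlim\Spec S/\mathfrak a^j$ is the subfunctor of $\Spec S$ on which $\mathfrak a$ is nilpotent, because $S$ is noetherian. So the left side has a pseudocoherent cotangent complex. A map of such complexes is a quasi-isomorphism if it is one at all closed points \cite[Lemma~4.1.5]{KPX}.

At $\bar\rho$, the tangent complex on the right has cohomology $H^{i+1}(G_K,\ad\bar\rho)$ in degree $i$. The comparison map is bijective in degrees $-1$ and $0$. In degree $1$, it is the usual injection into $H^2(G_K,\ad\bar\rho)$ of the dual of the space of minimal relations of the framed deformation ring. By the Euler characteristic formula, that ring has embedding dimension $d^2+d^2[K:\QQ_p]+\dim H^2(G_K,\ad\bar\rho)$. Theorem~\ref{T:known}(4) now shows that the injection is bijective, and that the left side has no tangent cohomology in higher degrees.
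\end{proof}

We identify $\calX$ with $\calX^\der$ from now on.

\subsection{Stable sublattices}

We describe the $\gamma$-stable sublattices of a $\gamma$-lattice as a zero locus in a Quot scheme.

\begin{notation}\label{N:quot}
Put $G=\GL_d^J$, with diagonal torus $T$ and upper triangular Borel subgroup $B$. We give the character lattice of $T$ its standard Euclidean norm.

Fix $N\in\ZZ_{\geq0}^J$. Let $X$ be the product over $j\in J$ of the Quot schemes of length $N_j$ quotients of $\FF[u]^d$. Write $M$ and $Q$ for the universal submodule and quotient. The variety $X$ is smooth, with tangent bundle $\Hom(M,Q)$, where homomorphisms are $u$-linear. The coefficients $e=(e_{j,i})$ of the characteristic polynomials of $u$ on $Q$ define a projective morphism to $\bbA^N=\prod_j\bbA^{N_j}$. Its fibers have dimension $(d-1)\sum N_j$, so it is flat.

Let $X_m\subset X$ be the subscheme on which all $e_{j,i}^m$ vanish. On it, $Q$ is killed by a power of $u$. For a ring $R$ put $\widehat X_R=X\times_{\bbA^N}\Spec R[[e]]$. On these schemes we regard $M$ and $Q$ as modules over power series in $u$.
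\end{notation}

\begin{defn}
Let $L$ be a $\gamma$-lattice over $R$. Locally on $R$ it is free. The composite $\gamma^*M\to\gamma^*L\cong L\to Q$ is then a section $\sigma$ of the vector bundle
\[
\calE=\Hom(\gamma^*M,Q).
\]
Let $Z(L,N)\subset\widehat X_R$ and $Z_m(L,N)\subset X_m\times\Spec R$ be its zero loci.
\end{defn}

A nullhomotopy of $\sigma$ is a lifting $\gamma^*M\to M$. Such a lifting is an isomorphism, by comparison of colengths. Thus these schemes classify $\gamma$-lattices $M$ with an equivariant map $M\to L$ of colength $N$; in particular they do not depend on the basis of $L$.

\begin{lemma}\label{L:nilpotent}
The functions $e$ are nilpotent on $Z(L,N)$.
\end{lemma}
\begin{proof}
We may treat the factors separately. On $Z(L,N)$, the ideal generated by the characteristic polynomial $f(u)$ of $u$ on $Q$ is $\gamma$-stable, being the Fitting ideal of $Q$. This condition defines a closed subscheme of $\Spec\FF[[e]]$, and we must show that it is artinian. If not, it has an $\FF[[x]]$-point with $f\neq u^N$. The roots of $f$ are topologically nilpotent and are permuted by $\gamma$, so they are zeros of $\gamma^n(u)-u$ for some $n>0$. But this is a nonzero element of $\FF[[u]]$, hence a unit times a power of $u$. So all the roots vanish, a contradiction.
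\end{proof}

\subsection{The stack of stable lattices}

We now introduce $\calW$ and its finite type pieces.

\begin{defn}
Let $\calW$ be the stack of pairs $(D,M)$, where $D$ is a point of $\calX$ and $M$ is a $\gamma$-lattice with an equivariant isomorphism $M[1/u]\cong D$. It is the disjoint union of the substacks $\calW^\ell$, $\ell\in\ZZ^J$, on which the relative length $[\varphi^*M:M]$ equals $\ell$.

For a $\gamma$-lattice $M$, let $t(M)$ denote the collection of coefficients of the characteristic polynomials of $\gamma-1$ on the factors of $M/uM$, the leading ones excepted. Let $\calY_{N,m}$ be the stack of $\gamma$-lattices $M$ with an equivariant map $M\to\varphi^*M$ which defines a point of $Z_m(\varphi^*M,N)$, and on which the $m$th powers of the functions $t(M)$ vanish.
\end{defn}

\begin{construction}\label{C:correspondence}
For $1\leq b\leq\infty$, let $G_b$ be the group scheme $R\mapsto\GL_d(\bfE_R^+/u^b)$, where $u^\infty=0$. Its quotient by $\gamma$-twisted conjugation, $\calM_b=[G_b/_\gamma G_b]$, is the stack of $\gamma$-modules over $\bfE^+/u^b$.

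Choose $a$ such that $u^aQ=0$ on $X_m$, and suppose that $pb\geq b+a+1$. For $L\in\calM_b$, the $\gamma$-module $\varphi^*L$ is defined modulo $u^{pb}$. This suffices to define $Z_m(\varphi^*L,N)$. It also determines the $\gamma$-module $M/u^{b+1}M$ for each point $M$ of that scheme, since $u^{pb}\varphi^*L\subseteq u^{b+1}M$.

Let $\calH_b$ be the stack of such pairs $(L,M)$ on which the $m$th powers of $t(L)$ vanish. It has two maps to $\calM_b$, namely $\mathrm{pr}_1(L,M)=L$ and $\mathrm{pr}_2(L,M)=M/u^bM$.
\end{construction}

\begin{lemma}\label{L:finite level}
For $b$ as above, $\calY_{N,m}\cong\calH_b\times_{\calM_b\times\calM_b}\calM_b$. In particular, $\calY_{N,m}$ is a derived algebraic stack of finite type with bounded coherent structure sheaf.
\end{lemma}
\begin{proof}
Write $\mathrm{Fix}_b$ for the fiber product. By definition $\calY_{N,m}=\mathrm{Fix}_\infty=\varprojlim\mathrm{Fix}_b$. We have $\calH_{b+1}=\calM_{b+1}\times_{\calM_b}\calH_b$, and the second projection of $\calH_{b+1}$ factors through a map $\tau:\calH_b\to\calM_{b+1}$. So a point of $\mathrm{Fix}_{b+1}$ consists of $h\in\calH_b$, a lifting $L$ of $\mathrm{pr}_1(h)$, and an isomorphism $L\cong\tau(h)$. Eliminating $L$ leaves a point of $\mathrm{Fix}_b$. Thus all the transition maps are isomorphisms. The last assertion holds because $\calM_b$ is smooth for finite $b$.
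\end{proof}

\begin{lemma}\label{L:W}\leavevmode
\begin{itemize}
\item[(1)] Each $\calW^\ell$ is an ind-stack whose terms are of the form $\calY_{N,m}$, mapping to $\calW^\ell$ by $M\mapsto u^nM$ for suitable $n$. The maps $\calY_{N,m}\to\calX$ are representable and proper.
\item[(2)] For $(D,L)\in\calW^\ell(R)$, we have $\calW^\ell\times_\calX\Spec R=\varinjlim_nZ(u^{-n}L,dn)$.
\item[(3)] For each connected component $\calX^\circ$ of $\calX$ there is an $\ell$ such that every map from an integral finite type $\FF$-scheme to $\calX^\circ$ lifts to $\calW^\ell$ after an alteration.
\end{itemize}
\end{lemma}
\begin{proof}
(1) The space of equivariant maps $M\to\varphi^*M[1/u]$ is the colimit of the spaces of equivariant maps $u^{-n}M\to\varphi^*(u^{-n}M)$. If such a map becomes invertible after inverting $u$, its cofiber is finite projective over the base, of rank $\ell+n(p-1)d$. The functions $e$ are then nilpotent, and continuity is equivalent to nilpotence of the functions $t$. This gives the presentation, on letting $n$ and $m$ tend to infinity. Properness can be checked on classical truncations, where $\gamma$-stability is a closed condition; so it follows from Theorem~\ref{T:known}(3).

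(2) If $[M:L]=v\in\ZZ^J$, then $[\varphi^*M:M]-[\varphi^*L:L]=p\,v'-v$, where $v'$ is a permutation of $v$. This vanishes only if $v=0$. So the fiber consists of the $\gamma$-lattices $M$ in $D$ with $[M:L]=0$. Now use Lemma~\ref{L:nilpotent}.

(3) At a geometric point there is a $\gamma$-stable lattice: take the sum of the translates of any lattice, which are finite in number by continuity. By unipotence, it has stable sublattices of colength one in each factor. Hence the set of $\ell$ which occur at the point is a full coset of $\{p\,v'-v:v\in\ZZ^J\}$.

By properness, a stable lattice at the geometric generic point of an integral scheme extends over an alteration, on which $\ell$ is constant. Thus the coset is constant on $\calX^\circ$, and any $\ell$ in it will do.
\end{proof}

\section{Functions on the space of stable sublattices}\label{S:fibers}

The operator $\varphi$ plays no role in this section. We show that $\RG(Z(L,N),\calO)$ is a finite projective module, and that it is generated by functions which depend only on the isomorphism class of the sublattice.

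\subsection{A weight estimate}

The following lemma is used both here and in \S\ref{S:proof}. Its proof is the local cohomology method of \cite{teleman2}, applied to a Bia\l ynicki-Birula stratification \cite{BB}. Let $X^\flat\to X$ be the bundle of complete flags in the factors of $M/uM$, and let $X^\flat_m$ be the preimage of $X_m$.

\begin{lemma}\label{L:weights}
Let $Y$ be $X$ or $X^\flat$. Let $E$ be a $T$-equivariant vector bundle on $Y_m$ whose fiber at each fixed closed point has the same weights as the tangent space of $Y$. Let $\calL$ be an equivariant line bundle on $Y_m$ whose weights at the fixed points all have norm $\rho$. If $\mu$ is a weight of
\[
H^q(Y_m,\textstyle\bigwedge^kE^\vee\otimes\calL),
\]
then $|\mu|\leq\rho$. If moreover $|\mu|=\rho$, then $q\leq k$.
\end{lemma}
\begin{proof}
Suppose that $|\mu|\geq\rho$. If $\lambda\neq\mu$ has norm $\rho$, then $\langle\mu,\lambda\rangle<\langle\mu,\mu\rangle$. Perturbing $\mu$ and rescaling, we find a generic cocharacter $\nu$ such that $\langle\nu,\lambda\rangle<\langle\nu,\mu\rangle$ for all such $\lambda$.

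The fixed points of $\nu$ are those of $T$. At such a point $M$ is a direct sum of $d$ ideals, and the flag, if present, is a coordinate flag. So each component $C$ of the fixed locus is a product of symmetric powers of $\bbA^1$; it is affine, and finite flat over $\bbA^N$.

Since $Y$ is smooth and projective over $\bbA^N$, it is stratified by the loci $Y_C$ attracted to the various $C$, and these can be ordered so as to give a filtration by closed subsets. Each $Y_C$ is an affine space bundle over $C$. Hence it is affine and flat over $\bbA^N$. Its functions have $\nu$-weights $\leq0$, and its normal bundle $\calN$, of rank $c$ say, has $\nu$-weights $<0$ along $C$. By flatness, $Y_C\cap Y_m$ is regularly embedded in $Y_m$ with codimension $c$.

The cohomology of $\bigwedge^kE^\vee\otimes\calL$ with supports in this stratum is therefore concentrated in degree $c$. It has an exhaustive filtration with graded pieces
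\[
\Gamma\bigl(Y_C\cap Y_m,\ (\mathrm{Sym}^n\calN^\vee)^\vee\otimes\det\calN\otimes\textstyle\bigwedge^kE^\vee\otimes\calL\bigr),\qquad n\geq0.
\]
The $\nu$-weights of this space are bounded above by those of the fibers along $C$. The positive $\nu$-weights of $E^\vee$ there are exactly the $c$ weights of $\calN^\vee$. So $\det\calN\otimes\bigwedge^kE^\vee$ has $\nu$-weights $\leq0$, and has $\nu$-weights $<0$ unless $k\geq c$. It follows that the stratum contributes to the weight $\mu$ only if $\calL$ has weight $\mu$ along $C$ and $k\geq c$; and it then contributes only in degree $q=c$.
\end{proof}

\subsection{Finiteness}

We combine the weight estimate with duality.

\begin{prop}\label{P:projective}
For any $\FF$-algebra $R$ and any $\gamma$-lattice $L$ over $R$, the complex $\RG(Z(L,N),\calO)$ is a finite projective $R$-module $P(L,N)$ placed in degree zero. Its formation commutes with base change.
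\end{prop}
\begin{proof}
Put $Z=Z(L,N)$ and $C=\RG(Z,\calO)$. This is the direct image of a Koszul complex under the flat projective map $\widehat X_R\to\Spec R[[e]]$, so it is perfect over $R[[e]]$. By Lemma~\ref{L:nilpotent}, each $e_{j,i}^m$ acts as zero on $C$ in the derived category for large $m$. Thus $C$ is a direct summand of $\RG(Z_m(L,N),\calO)$. So it is perfect over $R$, and it commutes with base change.

It is enough to treat the universal case $R=\calO(G_\infty)$. A perfect complex over this ring descends to some $\calO(G_b)$, so we need only check that the fibers at $\FF$-points lie in degree zero. Let then $R=\FF$. Lemma~\ref{L:weights}, with $E=\calE$ and $\rho=0$, gives $H^q(X_m,\bigwedge^k\calE^\vee)=0$ for $q>k$. Hence $\RG(Z_m(L,N),\calO)$ is connective, and so is $C$.

The rank of $\calE$ equals the dimension of $X$. Grothendieck duality for $\widehat X_R\to\Spec R[[e]]$, local duality for $R[[e]]$ over $R$, and the self-duality of the Koszul complex give
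\begin{equation}\label{E:duality}
\RHom_R(C,R)\cong\RG(Z,\omega_X\otimes\det\calE)\cong C.
\end{equation}
The second isomorphism holds because on $Z$ the isomorphism $\gamma^*M\cong M$ identifies $\calE$ with the tangent bundle of $X$. A connective self-dual complex of vector spaces lies in degree zero.
\end{proof}

\subsection{Generation by invariants}

We now write down the class of the diagonal of $Z(L,N)$.

\begin{defn}
Let $V=H^0(\calM_\infty,\calO)=\bigcup_bH^0(\calM_b,\calO)$ be the ring of invariants of $\gamma$-lattices. Evaluation on the sublattice $M$ gives a map $V\to P(L,N)$.

On $Z(L,N)\times_RZ(L,N)$, the vector bundle $\Hom(M_1,Q_2)$ has a linear action of $\gamma$. Put
\[
\beta=\det\bigl(1-\gamma\mid\Hom(M_1,Q_2)\bigr)\in P(L,N)\otimes_RP(L,N).
\]
\end{defn}

\begin{prop}\label{P:beta}
The tensor $\beta$ is nondegenerate.
\end{prop}
\begin{proof}
As before, we may assume $R=\FF$. We may also assume that $J$ has one element. In general $\Hom(M_1,Q_2)$ is a direct sum over $J$, and $\beta$ is the corresponding tensor product. We deform to a situation in which $Z(L,N)$ is reduced.

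Lift the series $\gamma(u)$ and the matrix $g$ of $\gamma$ on $L$ to $W(\FF)[[u]]$. Add to the lifts a generic polynomial $\sum_{i<2N}c_iu^i$ and a generic matrix polynomial $\sum_{i<2N}b_iu^i$. We obtain an automorphism $\tilde\gamma$ of $S[[u]]$ and a $\tilde\gamma$-lattice $\tilde L$ with matrix $\tilde g$, where $S$ is the power series ring over $W(\FF)$ in the $c_i$ and the entries of the $b_i$.

Define $\tilde Z\subset\widehat X_S$ and $\tilde\beta$ as before. By Lemma~\ref{L:nilpotent}, the image of $\tilde Z$ in $\Spec S[[e]]$ is finite over $S$. By Proposition~\ref{P:projective} and Nakayama's lemma, $\RG(\tilde Z,\calO)$ is a finite free $S$-module $\tilde P$ lifting $P(L,N)$. Under the isomorphism \eqref{E:duality} over $S$, the element $1$ corresponds to an $S$-linear form $\int:\tilde P\to S$.

Let $\Omega$ be an algebraic closure of $\Frac S$, and let $z\in\tilde Z(\Omega)$. We claim that
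\[
\delta(z):=\det(1-\tilde\gamma\mid\Hom(M_z,Q_z))\neq0.
\]
The support of $Q_z$ is a union of periodic orbits of $\tilde\gamma$. Let $x_1,\dots,x_n$ be one of them, so $n\leq N$, and put $q=\prod_i\tilde\gamma'(x_i)$. An $\Omega$-linear combination $\partial$ of the derivations $\partial/\partial c_i$ extends to $\Omega$ and satisfies
\[
\partial x_{i+1}=h(x_i)+\tilde\gamma'(x_i)\,\partial x_i,
\]
where $h$ can be any polynomial over $\Omega$ of degree $<2N$.

Taking $h$ nonzero at exactly one of the $x_i$ and going around the orbit, we see that $q\neq1$. Now take $h$ vanishing at all the $x_i$, with $h'$ nonzero at exactly one of them. Then all $\partial x_i$ vanish and $\partial q\neq0$. So $q$ is not a root of unity.

The operator $\tilde\gamma^n$ acts on the fiber of $\tilde L$ at $x_1$ by the product of the $\tilde g(x_i)$, in a suitable order. Derivations in the variables $b_i$ kill $q$ and the $x_i$, and move this product in any prescribed direction. Hence its eigenvalues $\tau_1,\dots,\tau_d$ satisfy $\tau_i/\tau_{i'}\notin q^\ZZ$ for $i\neq i'$.

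By successive approximation, the completed stalk of $\tilde L$ at $x_1$ therefore has the form $\bigoplus_i\Omega[[y]]v_i$, with $\tilde\gamma^ny=qy$ and $\tilde\gamma^nv_i=\tau_iv_i$. The eigenvalues of $\tilde\gamma^n$ on the vectors $y^kv_i$ are pairwise distinct. So there is no nonzero equivariant map from a stable submodule of finite colength to the corresponding quotient. This proves the claim.

The derivative of $\sigma$ at $z$ is the endomorphism $\tilde\gamma-1$ of the tangent space $\Hom(M_z,Q_z)$. So $\tilde Z_\Omega$ is a finite set of transverse zeros. By the residue formula \cite[III.9]{RD}, we have $\int f=\pm\sum_zf(z)/\delta(z)$, with a sign depending only on $dN$.

On the other hand, $\tilde\beta(z,z)=\delta(z)$. If $z\neq z'$, the natural map $M_z\to Q_{z'}$ is nonzero and equivariant, so $\tilde\beta(z,z')=0$. We conclude that
\[
\textstyle(1\otimes\int)\bigl(\tilde\beta\cdot(1\otimes f)\bigr)=\pm f\qquad(f\in\tilde P).
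\]
This identity holds over $\Omega$, hence over $S$, hence over $\FF$. It shows that $\beta$ is nondegenerate.
\end{proof}

\begin{cor}\label{C:generation}
The map $V\otimes R\to P(L,N)$ is surjective. Moreover, there is a bilinear map $\langle\,,\rangle_N:V\times V\to V$ such that, for every $\gamma$-lattice $L$ over $\FF$,
\[
\ker\bigl(V\to P(L,N)\bigr)=\{f\in V:\langle f,f'\rangle_N(L)=0\text{ for all }f'\in V\}.
\]
\end{cor}
\begin{proof}
Surjectivity can again be checked for $R=\FF$. The definition of $\beta$ does not involve the map $M_1\to L$. So $\beta$ is pulled back from $\calM_\infty\times Z(L,N)$, whose ring of functions is $V\otimes P(L,N)$. The left tensor factors of $\beta$ thus lie in the image of $V$, and they span $P(L,N)$ by Proposition~\ref{P:beta}.

The inverse of $\beta$ is a perfect pairing on $P(L,N)$, functorial in $(R,L)$. Applied to the images of $f,f'\in V$ in the universal case, it gives an invariant element of $\calO(G_\infty)$. We take this to be $\langle f,f'\rangle_N$.
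\end{proof}

\section{Vanishing of cohomology}\label{S:vanishing}

We now prove the main theorem, granting one statement whose proof is postponed to \S\ref{S:proof}.

\subsection{Statement of the key theorem}

\begin{theorem}\label{T:key}
For all $N$ and $m$, the following hold.
\begin{itemize}
\item[(1)] The complex $\RG(\calY_{N,m},\calO)$ is connective.
\item[(2)] The image of $V\to H^0(\calY_{N,m},\calO)$ is finite-dimensional.
\end{itemize}
\end{theorem}

\begin{notation}
For the rest of this section, we replace $\calX$ by one of its connected components. We choose $\ell$ as in Lemma~\ref{L:W}(3), and write $\calW$ for the part of $\calW^\ell$ above this component. By Lemma~\ref{L:W}(1), we have $\calW=\varinjlim_a\calY_a$, where each $\calY_a$ is open and closed in some $\calY_{N,m}$.

Twisting lattices by a power of $u$ induces an automorphism of $V$. So by Theorem~\ref{T:key}(2), the image $V_a$ of $V$ in $H^0(\calY_a,\calO)$ is finite-dimensional. Put $\widehat V=\varprojlim V_a$; this is a linearly compact vector space.
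\end{notation}

\subsection{Constancy of the fibers}

The fibers of $\calW\to\calX$ vary, but their rings of functions do not.

\begin{prop}\label{P:constant}
There is a nonzero closed subspace $V'\subseteq\widehat V$, with images $V'_a\subseteq V_a$, which has the following property. For every finite type integral domain $R$ over $\FF$ and every $(D,L)\in\calW(R)$, restriction to the fiber $\calW\times_\calX\Spec R$ gives a pro-isomorphism
\[
(V_a'\otimes R)_a\longrightarrow\bigl(P(u^{-n}L,dn)\bigr)_n.
\]
\end{prop}
\begin{proof}
For $x\in\calX(\FF)$, let $I_x\subseteq\widehat V$ be the closed ideal of functions vanishing on the fiber of $\calW$ over $x$. It is a proper ideal, as the fiber is nonempty.

Let $(D,L)\in\calW(R)$ be as in the statement. Evaluation at $L$ maps $V$ onto a finite-dimensional subalgebra of the domain $R$, that is, onto $\FF$. So each element of $V$ takes the same value at all the specializations $L_x$, for $x$ a closed point of $\Spec R$. By Corollary~\ref{C:generation}, the kernel $I_n$ of the surjection $V\to P(u^{-n}L_x,dn)$ is therefore independent of $x$. Since $R$ is reduced and $P(u^{-n}L,dn)$ is projective, we obtain
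\[
(V/I_n)\otimes R\cong P(u^{-n}L,dn).
\]
By Lemma~\ref{L:W}(2) and linear compactness, $\widehat V/I_x=\varprojlim_nV/I_n$. In particular $I_x$ is the same for all closed points $x$ of $\Spec R$.

The ideal $I_x$ does not depend on a choice of lattice. So Lemma~\ref{L:W}(3) and the connectedness of $\calX$ show that it is the same for all $x\in\calX(\FF)$. Take $V'$ to be a closed complement to it.
\end{proof}

\subsection{Descent}

We pass from this statement about fibers to the direct image of $\calO_\calW$.

\begin{notation}
By Proposition~\ref{P:classical}, we may choose compatible factorizations $\calY_a\to\calX_{j(a)}\subset\calX$ with $j(a)\to\infty$. Let $\calK_a$ be the derived direct image of $\calO_{\calY_a}$ on $\calX$. By properness, it is bounded with coherent cohomology. There are maps
\[
\theta_a:V'_a\otimes\calO_{\calX_{j(a)}}\longrightarrow\calK_a,
\]
compatible with the transition maps in the derived category.
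\end{notation}

\begin{prop}\label{P:free}
The maps $\theta_a$ induce a pro-isomorphism on cohomology sheaves in every degree.
\end{prop}
\begin{proof}
We may work on a smooth chart $\Spf S\to\calX$, with largest ideal of definition $\mathfrak a$. Let $S/\mathfrak a\to R$ be a map to a finite type domain such that the resulting point of $\calX$ lifts to $(D,L)\in\calW(R)$. We first show that the maps $\theta_a\Lotimes_SR$ give pro-isomorphisms on cohomology.

By the Artin--Rees lemma, the cohomology of the source is pro-isomorphic to $(V'_a\otimes R)_a$, placed in degree zero. By base change, the target is $\RG(\calY_a\times_\calX\Spec R,\calO)$. For fixed $a$ and in a fixed degree, its cohomology is unchanged when this derived space is replaced by a sufficiently high Postnikov truncation. These truncations give one presentation of $\calW\times_\calX\Spec R$ as an ind-stack, and Lemma~\ref{L:W}(2) gives another. So by Proposition~\ref{P:projective}, the cohomology of the target is pro-isomorphic to $(P(u^{-n}L,dn))_n$ in degree zero. Now Proposition~\ref{P:constant} applies.

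Call an $S$-module $U$ \emph{good} if the maps
\[
\varinjlim_a\Ext^i_S(\calK_a,U)\longrightarrow\varinjlim_a\Ext^i_S(V'_a\otimes S/\mathfrak a^{j(a)},U)
\]
are bijective for all $i$. Good modules are closed under extensions, direct summands and filtered colimits. We have just seen that $\Frac R$ is good.

By Lemma~\ref{L:W}(3), the residue field of every prime containing $\mathfrak a$ is a direct summand of such a module $\Frac R$. So these residue fields are good, and hence so are their injective hulls. A map of pro-systems of finite $\mathfrak a$-power torsion modules is a pro-isomorphism if it becomes bijective under $\varinjlim\Hom_S(-,U)$ for all these injective hulls $U$. This gives the result.
\end{proof}

\begin{theorem}\label{T:main}
For $i>0$, the system $(H^i(\calX_j,\calO))_j$ is pro-zero.
\end{theorem}
\begin{proof}
Consider the maps
\[
V'_a\otimes H^i(\calX_{j(a)},\calO)\longrightarrow H^i(\calX,\calK_a)\longrightarrow H^i(\calX,\tau^{\geq0}\calK_a).
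\]
The composite is a pro-isomorphism, by Proposition~\ref{P:free} and the first quadrant spectral sequence for $\tau^{\geq0}\calK_a$. The middle term is $H^i(\calY_a,\calO)$, which vanishes by Theorem~\ref{T:key}(1). So the first system is pro-zero. As $V'\neq0$, the system $(H^i(\calX_{j(a)},\calO))_a$ is a direct summand of it.
\end{proof}

Together with Lemma~\ref{L:mod p}, this gives the theorem of the introduction.

\section{Proof of the key theorem}\label{S:proof}

It remains to prove Theorem~\ref{T:key}. Nothing from \S\ref{S:vanishing} is used here. We express the cohomology as a trace, write that trace as a colimit of truncated traces, and compare each of these with its value at a degenerate pair of operators.

\subsection{Preliminary reductions}

We first replace $G$ by a solvable group.

\begin{notation}
Fix $N$ and $m$, and put $\calY=\calY_{N,m}$. Let $\calY^\flat\to\calY$ be the stack of $\gamma$-stable complete flags in $M/uM$. It is the pullback of $[B/B]\to[G/G]$.
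\end{notation}

\begin{lemma}\label{L:flags}
The complex $\RG(\calY,\calO)$ is a direct summand of $\RG(\calY^\flat,\calO)$, by pullback.
\end{lemma}
\begin{proof}
We choose the flag one line at a time. Let $g$ be an automorphism of a vector bundle $U$ of rank $r$. The space of $g$-stable lines is the zero locus in $\mathbb P(U)\times\bbA^1$ of the section $(g-x)v$ of $U(1)$, where $v$ is the tautological vector and $x$ is the coordinate on $\bbA^1$. When we push the Koszul complex forward to $\bbA^1$, only its two extreme terms survive. The differential between them is the resultant $\pm\det(g-x)$. So the direct image of the structure sheaf on the base is $\calO[x]/(\det(x-g))$, which is free with basis $1,x,\dots,x^{r-1}$.
\end{proof}

\begin{notation}\label{N:flagged}
Fix a finite $b$ as in Construction~\ref{C:correspondence}. Let $I\subset G_b$ be the preimage of $B$, and put $\calM=[I/_\gamma I]$. Let $\calH$ be obtained from $\calH_b$ by adding stable flags in $L/uL$ and in $M/uM$. By Lemma~\ref{L:finite level},
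\[
\calY^\flat=\calH\times_{\calM\times\calM}\calM.
\]
The stack $\calH$ is the quotient by $I$ of a derived closed subscheme of $X_m^\flat\times I$, where $I$ acts on $X_m^\flat$ through $\varphi$. This subscheme is cut out successively by the section $\sigma$ of $\calE$, by the section $\gamma$ of $\End(M/uM)/\mathfrak b$, and by the functions $t(L)^m$. Here $\mathfrak b$ denotes the endomorphisms preserving the flag.

Put $\calE^\flat=\calE\oplus\End(M/uM)/\mathfrak b$. This bundle satisfies the hypothesis of Lemma~\ref{L:weights}. The structure sheaf of $\calH$ has a finite filtration whose graded pieces are direct summands of
\begin{equation}\label{E:koszul}
\textstyle\bigwedge^k(\calE^\flat)^\vee[k+k'],\qquad k,k'\geq0.
\end{equation}
For a character $\lambda$ of $T$, let $\calL_\lambda$ be the corresponding line bundle on $\calM$. Its pullback by $\mathrm{pr}_2$ comes from a line bundle on $X_m^\flat$. The weights of that bundle at the fixed points are obtained from $\lambda$ by permuting coordinates, so they have norm $|\lambda|$.
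\end{notation}

\subsection{Cohomology as a trace}

For a dg category $\scrC$ and a bimodule $\scrF$, we write $\HH(\scrC,\scrF)$ for the derived tensor product of $\scrF$ with the diagonal bimodule. It is computed by the cyclic bar complex, and is unchanged when $\scrC$ is replaced by its thick envelope; see for instance \cite{keller}. When $\scrF=\RHom(-,\Theta-)$ for an exact endofunctor $\Theta$, we write $\Tr(\Theta)$. This construction is exact in $\Theta$, and $\Tr(\Theta_1\Theta_2)\cong\Tr(\Theta_2\Theta_1)$ for functors going back and forth between two categories.

\begin{defn}
Let $\scrC$ be the dg category with objects the $\calL_\lambda$ and with morphisms $\RHom_\calM(\calL_\lambda,\calL_\mu)$. Let $\scrC_\rho$ be the full subcategory on the finitely many objects with $|\lambda|\leq\rho$. Put
\[
\scrF(\lambda,\mu)=\RHom_\calH(\mathrm{pr}_1^*\calL_\lambda,\mathrm{pr}_2^*\calL_\mu),\qquad C_\rho=\HH(\scrC_\rho,\scrF).
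\]
\end{defn}

The stack $\calM$ has infinite cohomological dimension, so we check the trace formula directly.

\begin{lemma}\label{L:trace}
We have $\RG(\calY^\flat,\calO)\cong\HH(\scrC,\scrF)=\varinjlim_\rho C_\rho$. Under this isomorphism, the pullback $\RG(\calH,\calO)\to\RG(\calY^\flat,\calO)$ factors through $C_0$.
\end{lemma}
\begin{proof}
For a complex $P$ on $\calM\times\calM$, put $\Phi(P)=\RG(\calH,(\mathrm{pr}_1,\mathrm{pr}_2)^*P)$. By the K\"unneth formula, the bundles $\calL_\lambda^{-1}\boxtimes\calL_\mu$ form a copy of $\scrC^{\mathrm{op}}\otimes\scrC$, and the restriction of $\Phi$ to this category is $\scrF$. Consider the evaluation map
\[
\scrF\Lotimes_{\scrC^{\mathrm{op}}\otimes\scrC}\RHom(-,P)\longrightarrow\Phi(P).
\]
It is an isomorphism when $P$ is one of these bundles. Every simple representation of $I\times I$ is a character. So it is also an isomorphism for bounded complexes with terms $\calO\otimes U$, where $U$ is a finite-dimensional representation of $I\times I$.

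A bounded complex with terms $\calO\otimes U$, where the $U$ are arbitrary rational representations, is a filtered union of such complexes. Both sides commute with uniformly bounded filtered colimits. So the map is an isomorphism in this case too.

This applies to $P=\Delta_*\calO$, where $\Delta$ is the diagonal of $\calM$. Indeed, $I$ is the unit group of a finite-dimensional algebra $\mathfrak i$. The diagonal is defined in $I\times I\times I$ by the equation $hg_1=g_2\gamma(h)$ in $\mathfrak i$. The associated Koszul resolution has terms $\calO\otimes(\calO(I)\otimes\bigwedge^k\mathfrak i^\vee)$.

Now $\RHom(-,\Delta_*\calO)$ is the diagonal bimodule, and $\Phi(\Delta_*\calO)=\RG(\calY^\flat,\calO)$ because $\Delta$ is affine. This gives the first isomorphism. The colimit formula is clear from the cyclic bar complex. The pullback from $\calH$ is induced by $\calO\to\Delta_*\calO$, so it is the inclusion of the term $\scrF(0,0)$ of that complex.
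\end{proof}

\subsection{Degeneration}

We now rescale the variable $u$.

\begin{construction}\label{C:family}
Let $\Lambda=\FF[s]$, and define $\Lambda$-linear operators by
\[
\gamma_s(u)=s^{-1}\gamma(u)|_{u\mapsto su},\qquad\varphi_s(u)=s^{-1}\varphi(u)|_{u\mapsto su},
\]
with the same action on $J$ as before. They commute, and $\varphi_s(u)$ is divisible by $u^p$. Hence $\calM$, $\calH$, $\scrC_\rho$ and $\scrF$ can be defined over $\Lambda$ by the same formulas. Let $\widetilde C_\rho$ be the resulting Hochschild complex relative to $\Lambda$. Its formation commutes with derived specialization of $s$, and its fiber at $s=1$ is $C_\rho$.

The operators are homogeneous if $u$ has degree $1$ and $s$ has degree $-1$. The equations $e^m=0$ and $t^m=0$ are homogeneous as well. So the whole construction is $\mathbb G_m$-equivariant, and $\widetilde C_\rho$ is a complex of graded $\Lambda$-modules. We call this grading the \emph{loop degree}.
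\end{construction}

\begin{lemma}\label{L:bounded}
For each $\rho$, the loop degrees occurring in the cohomology of $\widetilde C_\rho$ are bounded above.
\end{lemma}
\begin{proof}
The coefficient of $u^i$ in a matrix is a function of loop degree $-i$. So $\calO(I)\otimes\Lambda$ lies in degrees $\leq0$. The morphism complexes of $\scrC_\rho$ are computed by group cochains of $I$ with values in twists of this ring by characters, so they too lie in degrees $\leq0$.

Similarly, $\scrF(\lambda,\mu)$ is computed by group cochains with values in a complex whose total cohomology is finitely generated over $\calO(I)\otimes\Lambda$, because $X_m^\flat$ is projective. Its degrees are therefore bounded above. There are only finitely many pairs $(\lambda,\mu)$, and each term of the cyclic bar complex contains just one factor $\scrF(\lambda,\mu)$.
\end{proof}

This bound depends on $\rho$, which is the reason for the truncation.

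\begin{prop}\label{P:special fiber}
The fiber of $\widetilde C_\rho$ at $s=0$ is connective. For $\rho=0$, the dimension of its cohomology is finite and bounded independently of $b$.
\end{prop}
\begin{proof}
We work at $s=0$ throughout. By Notation~\ref{N:discs}, the operator $\gamma_s$ becomes the identity and $\varphi_s$ sends $u$ to $0$. So the $\gamma$-lattice $\varphi^*L$ depends only on $L/uL$. Let $r:\calM\to[B/B]$ be reduction modulo $u$. Then $\mathrm{pr}_1$ is the base change along $r$ of a map $q_1:\calH'\to[B/B]$, and $\mathrm{pr}_2$ factors through a map $q_2:\calH'\to\calM$. Putting $\Theta=q_{1*}q_2^*$, we have by flat base change
\[
\scrF(\lambda,\mu)=\RHom_\calM(\calL_\lambda,r^*\Theta\calL_\mu).
\]
We also write $\calL_\lambda$ for the line bundle on $[B/B]$ given by $\lambda$. Let $\scrD_\rho$ be the thick subcategory generated by those with $|\lambda|\leq\rho$.

By \eqref{E:koszul}, the complex $\Theta\calL_\lambda$ has a finite filtration whose graded pieces are direct summands of
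\begin{equation}\label{E:pieces}
\calO(B)\otimes\RG\bigl(X_m^\flat,\textstyle\bigwedge^k(\calE^\flat)^\vee\otimes\mathrm{pr}_2^*\calL_\lambda\bigr)[k+k'].
\end{equation}
The cohomology of the second factor is a finite-dimensional representation of $B$. By Lemma~\ref{L:weights}, its weights have norm at most $|\lambda|$. Hence $\Theta$ maps the thick envelope of $\scrC_\rho$ into $\scrD_\rho$, and $r^*$ maps $\scrD_\rho$ back into that envelope. The complex in question is therefore
\[
\Tr(r^*\Theta)\cong\Tr(\Theta r^*\mid\scrD_\rho).
\]

The morphisms between $\calL_\lambda$ and $\calL_\mu$ on $[B/B]$ are computed by $T$-invariant cochains of the unipotent radical of $B$, with values in $\calO(B)$ twisted by $\mu-\lambda$. Looking at weights, we see that they vanish unless $\mu-\lambda$ is a sum of positive roots, and that they reduce to $\calO(T)$ in degree zero if $\mu=\lambda$. Thus $\scrD_\rho$ has a finite semiorthogonal decomposition indexed by $\lambda$, each piece being the category of perfect $\calO(T)$-modules.

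Consider the functor of restricting to $[T/T]$ and taking the part of weight $\lambda$. It is the identity on the piece indexed by $\lambda$ and kills the others, so it is the projection onto that piece. The identity functor of $\scrD_\rho$ is filtered by these projections. Hence $\Tr(\Theta r^*\mid\scrD_\rho)$ has a finite filtration with graded pieces
\[
\HH(\calO(T),U_\lambda),\qquad|\lambda|\leq\rho,
\]
where $U_\lambda$ is a bimodule whose underlying complex is the weight $\lambda$ part of $(\Theta\calL_\lambda)|_{[T/T]}$.

By \eqref{E:pieces} and the second assertion of Lemma~\ref{L:weights}, each $U_\lambda$ is connective. So is its Hochschild homology, since $\calO(T)$ is an ordinary ring. This proves the first claim.

The complex $U_0$ is independent of $b$. It is perfect over $\calO(T)$ and supported at the identity, because of the equations $t^m=0$. So its total cohomology has finite dimension, and that of $\HH(\calO(T),U_0)$ is at most $2^{\dim T}$ times as large.
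\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:key}]
Put $H^i=H^i(\widetilde C_\rho)$. The quotient $H^i/sH^i$ injects into the $i$th cohomology group of the fiber at $s=0$. For $i>0$, Proposition~\ref{P:special fiber} gives $H^i=sH^i$. As $s$ has loop degree $-1$, Lemma~\ref{L:bounded} forces $H^i=0$. So $\widetilde C_\rho$ is connective, and hence so is its fiber $C_\rho$ at $s=1$. Lemmas~\ref{L:trace} and \ref{L:flags} now give (1).

For $\rho=0$, the same argument shows that $H^0$ is generated over $\Lambda$ by $c$ elements, with $c$ independent of $b$. Therefore $H^0(C_0)=H^0/(s-1)H^0$ has dimension at most $c$. By Lemma~\ref{L:trace}, the map $H^0(\calM_b,\calO)\to H^0(\calY^\flat,\calO)$ factors through this space. Letting $b$ grow, we find that the image of $V$ in $H^0(\calY^\flat,\calO)$ has dimension at most $c$. Lemma~\ref{L:flags} gives (2).
\end{proof}

\section{Applications}\label{S:applications}

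We finish with some consequences of the main theorem. In this section $\calX$ is again the stack over $\ZZ_p$, and $\overline\calX$ is its reduction modulo $p$.

\subsection{The formal stack}

\begin{cor}\label{C:formal}
For $i\geq2$, we have $H^i(\calX,\calO)=H^i(\overline\calX,\calO)=0$. Every $\mathbb G_a$-torsor on $\calX$ or $\overline\calX$ is trivial on each closed algebraic substack.
\end{cor}
\begin{proof}
Apply the main theorem to the exact sequence
\[
0\to{\varprojlim_j}^1H^{i-1}(\calX_j,\calO)\to H^i(\calX,\calO)\to\varprojlim_jH^i(\calX_j,\calO)\to0
\]
and to its analogue for $\overline\calX$.
\end{proof}

\begin{cor}
Every line bundle on $\overline\calX$ lifts to $\calX$.
\end{cor}
\begin{proof}
Since $\calX$ is flat over $\ZZ_p$, the obstruction to lifting from modulo $p^a$ to modulo $p^{a+1}$ lies in $H^2(\overline\calX,\calO)$. This group vanishes by Corollary~\ref{C:formal}.
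\end{proof}

\subsection{The reduced stack}

The stack $\calX_\red$ is a union of components labelled by Serre weights \cite{EG}, which meet in a complicated way. The following statement requires no knowledge of their intersections.

\begin{cor}
For each $i>0$, Frobenius acts nilpotently on $H^i(\calX_\red,\calO)$. Consequently $H^i_{\text{\'et}}(\calX_\red,\ZZ/p)=0$ for $i\geq2$, and every $\ZZ/p$-torsor on $\calX_\red$ is the Artin--Schreier covering attached to a global function. The same statements hold after base change to $\FF$.
\end{cor}
\begin{proof}
Choose $j$ such that $H^i(\overline\calX_j,\calO)\to H^i(\calX_\red,\calO)$ is zero, and choose $n$ with $p^n\geq j$. Raising local lifts to the power $p^n$ defines a map of sheaves of rings $\calO_{\calX_\red}\to\calO_{\overline\calX_j}$. Its composite with restriction is the $n$th power of Frobenius $\mathrm{Fr}$. So $\mathrm{Fr}^n$ kills $H^i(\calX_\red,\calO)$, and $\mathrm{Fr}-1$ is bijective on this group. The remaining assertions follow from the Artin--Schreier sequence.
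\end{proof}

\end{document}
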